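\documentclass[12pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath, amssymb, times}
\theoremstyle{plain}
\newtheorem{dummy}{anything}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{corollary}[dummy]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ex}{\operatorname{ex}}

\begin{document}

\title{Uniqueness of Stein fillings of unit cotangent bundles of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the canonical contact structure on the unit cotangent bundle of a closed hyperbolic surface, orientable or not, has a unique Stein filling up to Stein deformation. Every Stein filling is symplectomorphic rel boundary to a star-shaped domain in the cotangent bundle. For a nonorientable surface other than the projective plane, every weak symplectic filling is deformation equivalent to a blow-up of the disk cotangent bundle.
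\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed connected Riemannian surface, orientable or not. The Liouville form $\lambda_{can}$ of $T^*S$ restricts to a contact form on the unit cotangent bundle $ST^*S$, whose kernel is the canonical contact structure $\xi_{can}$. The disk cotangent bundle $DT^*S$ is a Stein filling of $(ST^*S,\xi_{can})$, and one would like to know whether there are others.

For the sphere, the minimal symplectic filling is unique up to diffeomorphism by McDuff \cite{mc}, and the Stein filling is unique up to Stein deformation by Hind \cite{hi}. For the torus, Wendl \cite{we} proved that the minimal strong filling is unique up to symplectic deformation.

For an orientable surface of genus at least two, Sivek and Van Horn-Morris \cite{sm} showed that Stein fillings are s-cobordant rel boundary to $DT^*S$. They left the homeomorphism type open, since the topological s-cobordism theorem is not available for surface groups. Li, Mak and Yasui \cite{lmy} computed the homology of the exact fillings. They also observed that minimal strong fillings are far from unique (see also \cite{gz}).

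Let $N_k$ be the connected sum of $k$ projective planes. Using the planar open book of Oba and Ozbagci \cite{oo}, Li and Ozbagci \cite{lo} proved that, for $k\geq 2$, the minimal weak fillings of $ST^*N_k$ are s-cobordant to $DT^*N_k$. This determines the homeomorphism type for the Klein bottle $N_2$. To our knowledge, the homeomorphism type of the Stein fillings had not been determined for any surface of negative Euler characteristic.

Here we classify the Stein fillings for all of these surfaces.

\begin{theorem}\label{thm: main}
Let $S$ be a closed connected surface with $\chi(S)<0$, orientable or not, and let $W$ be a Stein filling of $(ST^*S,\xi_{can})$.
\begin{enumerate}
\item $W$ is symplectomorphic rel boundary to a star-shaped domain in $T^*S$. In particular, $W$ is diffeomorphic rel boundary to $DT^*S$.
\item $W$ is Stein deformation equivalent to $DT^*S$.
\end{enumerate}
\end{theorem}

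The meaning of (1) is as follows. A filling comes with an identification of its cooriented contact boundary with $(ST^*S,\xi_{can})$. A Stein filling $(W,J_W)$ is given the Liouville form $-d\phi_W\circ J_W$, where $\phi_W$ is any strictly plurisubharmonic defining function. The Liouville form of a Stein or strong filling restricts to a contact form $\alpha$ for $\xi_{can}$. There is a unique fiberwise star-shaped domain $D_\alpha\subset T^*S$ such that radial projection identifies $(\partial D_\alpha,\lambda_{can})$ with $(ST^*S,\alpha)$. The assertion is that the resulting map $\partial W\to\partial D_\alpha$ extends to a symplectomorphism $W\to D_\alpha$.

In the nonorientable case the Stein hypothesis can be dropped. This replaces the s-cobordism in the main theorem of \cite{lo} by a symplectic deformation.

\begin{corollary}\label{cor: nonor}
For $k\geq 2$, every weak symplectic filling of $(ST^*N_k,\xi_{can})$ is symplectic deformation equivalent to $DT^*N_k$ or a blow-up of it, and every Stein filling is Stein deformation equivalent to $DT^*N_k$. For $k\geq 3$, every minimal strong filling is symplectomorphic rel boundary to a star-shaped domain in $T^*N_k$.
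\end{corollary}

The case $k=2$ is a direct application of the work of Lisi, Van Horn-Morris and Wendl \cite{lvw}, and is included for completeness. Both ranges of $k$ are sharp. For $k=1$ there are two minimal fillings \cite{mc}. For $k=2$ there are contactomorphisms of the boundary which do not extend over $DT^*N_2$ \cite{oz}.

For orientable $S$, the examples in \cite{lmy} show that Theorem~\ref{thm: main} fails for minimal strong fillings. We do not settle whether part (1) holds for all exact fillings. The Stein condition is used in Theorem~\ref{thm: asph} and Lemma~\ref{lem: depth}.

The proof follows Gromov's method of two transverse families of holomorphic spheres \cite{gr}. Versions of this method appear in \cite{we} for the torus, and in \cite{gwy} for Lagrangians in $T^*N_2$. We model the universal cover of $T^*S$ on the bidisk in $\CP^1\times\CP^1$, and insert the universal cover of $W$. The resulting manifold is not compact, and no vertical or horizontal sphere through the bidisk survives the insertion. Some of the conics $zw=c$ do survive. The main step is a compactness estimate for their deformations, which forces one of them to break into a vertical and a horizontal sphere.

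\subsection{Notation}
We write $\D$ for the open unit disk with the metric of curvature $-1$, and $\sigma$ for its area form. The Levi form of a function $\psi$ on an almost complex manifold is $\Lv\psi(v)=-d(d\psi\circ J)(v,Jv)$. We call $\psi$ \emph{$J$-convex} if $\Lv\psi(v)>0$ for all $v\neq0$. Such a function has no local maximum on a $J$-holomorphic curve.

We use positivity of intersections, the adjunction formula and Gromov compactness, for which we refer to \cite{web}. We also use that, in an almost complex $4$-manifold, an embedded $J$-sphere of square zero has a neighborhood smoothly fibered by such spheres \cite{hls}. None of these results requires $J$ to be generic.

\section{Conics in the universal covers of the fillings}\label{sec: conics}

The aim of this section is Proposition~\ref{prop: conics}, which produces the first vertical and horizontal spheres. We start with the standard filling.

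Write $S=\D/\Gamma$, and let $\Gamma^+\subset\Gamma$ be the orientation-preserving subgroup. Let $B=\D\times\D\subset Q=\CP^1\times\CP^1$, with coordinates $(z,w)$ and complex structure $J_0$. An isometry $\gamma$ of $\D$ acts holomorphically on $Q$ by
$$(z,w)\mapsto(\gamma z,\overline{\gamma\bar w})\qquad\text{or}\qquad (z,w)\mapsto(\gamma\bar w,\overline{\gamma z}),$$
according as $\gamma$ preserves or reverses orientation. The quotient $B/\Gamma^+$ is classical in complex analysis (cf.\ \cite{do}). Let $\delta$ be the hyperbolic distance from $z$ to $\bar w$, and put
$$u=zw,\qquad \varrho=\tanh(\delta/2)=\frac{|z-\bar w|}{|1-u|},\qquad \beta(z)=-\log(1-|z|^2),$$
\begin{equation}\label{eq: phi}
\phi_0=-\log(1-\varrho^2)=\beta(z)+\beta(w)+2\log|1-u|.
\end{equation}
The function $\phi_0$ and the form $\lambda_0=-d\phi_0\circ J_0$ are invariant under all isometries, and $\omega_0=d\lambda_0$ equals $\sigma\oplus\sigma$.

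\begin{lemma}\label{lem: model}
There is a diffeomorphism $B/\Gamma\to T^*S$ taking $\lambda_0$ to $\lambda_{can}$ and $2\sinh(\delta/2)$ to the fiberwise norm.
\end{lemma}

\begin{proof}
Let $m:B\to\D$ send $(z,w)$ to the midpoint of $z$ and $\bar w$. The fiber $m^{-1}(0)$ is the fixed set of the antiholomorphic involution $(z,w)\mapsto(-\bar w,-\bar z)$, which preserves $\phi_0$. So $\lambda_0$ vanishes on this fiber, and by invariance on every fiber. It therefore defines an equivariant map $B\to T^*\D$ over $m$ which pulls $\lambda_{can}$ back to $\lambda_0$. This is a local diffeomorphism because $\omega_0$ is nondegenerate. Evaluating $\lambda_0$ on infinitesimal isometries shows that $(t,-t)$, for $0\leq t<1$, is sent to a covector conormal to the real axis, of norm $4t/(1-t^2)=2\sinh(\delta/2)$. Hence the map is bijective.
\end{proof}

We identify $B/\Gamma$ with $T^*S$, and give $DT^*S$ the Stein structure $J_0$. The only topological input that we need is the following.

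\begin{theorem}[{\cite[Theorem 4.4, Proposition 4.9]{sm}, \cite[Propositions 3.1, 3.2]{lo}}]\label{thm: asph}
If $\chi(S)<0$, then every Stein filling $W$ of $(ST^*S,\xi_{can})$ is aspherical, and $\pi_1(W)\cong\pi_1(S)$.
\end{theorem}

An almost complex structure on $B$ is called \emph{split} if it preserves the tangent planes of both factors and induces their usual orientations. Split structures will be needed in Section~\ref{sec: stein}, so we treat them together with Stein fillings.

\begin{definition}\label{def: adm}
Let $(M,J)$ be a contractible almost complex $4$-manifold on which $\Gamma$ acts freely and properly discontinuously, preserving $J$. Suppose we are given a tube $T=\{\varrho\leq r\}\subset B$ with $0<r<1$, an invariant domain $V\subset M$ with $V/\Gamma$ compact, and an equivariant identification $(M\setminus\Int V,J)=(B\setminus\Int T,J_0)$. We call $(M,J)$ \emph{admissible} if one of the following holds.
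\begin{enumerate}
\item[(a)] There is an invariant $J$-convex function $\phi$ on $M$ which equals $\phi_0$ outside $V$.
\item[(b)] $M=B$, $V=T$, and $J$ is split.
\end{enumerate}
\end{definition}

Let $\widehat W=W\cup(T^*S\setminus D_\alpha)$ be the completion of a Stein filling $W$, and let $\lambda$ be its Liouville form. We use the same symbols for objects on $\widehat W$ and for their lifts.

\begin{lemma}\label{lem: adm}
After a constant is added to $\phi_W$, the pair $(J_W,\phi_W)$ extends to a pair $(J,\phi)$ on $\widehat W$ such that $\lambda=-d\phi\circ J$, the function $\phi$ has no critical points outside $W$, and the universal cover $M$ of $\widehat W$ is admissible of type (a).
\end{lemma}

\begin{proof}
Choose $r$ with $D_\alpha\subset\Int T/\Gamma$, and let $Z$ be the Liouville vector field. Make $\phi_W$ negative. Extend it to a function $\phi$ which satisfies $d\phi(Z)>0$ outside $W$ and equals $\phi_0$ near $\{\varrho\geq r\}$. Outside $\Int W$ the plane field $\xi=\ker d\phi\cap\ker\lambda$ is symplectic. For a $d\lambda$-compatible $J$, the equation $\lambda=-d\phi\circ J$ prescribes $J$ on the symplectic complement of $\xi$ and leaves a contractible choice on $\xi$. So there is a solution which equals $J_W$ on $W$ and $J_0$ near $\{\varrho\geq r\}$.

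The map $\pi_1(\partial W)\to\pi_1(W)$ is onto, since $W$ is Stein. By Theorem~\ref{thm: asph} its target is a hyperbolic surface group. Such a group is Hopfian and has no nontrivial cyclic normal subgroup. Hence the kernel is exactly the subgroup generated by the circle fiber, and the preimage of $\{\varrho\geq r\}$ in $M$ is $B\setminus\Int T$. Finally, $M$ is contractible because $W$ is aspherical.
\end{proof}

For the rest of this section we fix an admissible pair $(M,J)$. Put $a=2/(1-r)$ and $b=(1-r^2)^{-1/2}$. On $T$ we have
\begin{equation}\label{eq: tube}
|1-u|\leq a(1-|z|),\qquad |1-u|\leq a(1-|w|),\qquad |1-u|\leq b(1-|u|).
\end{equation}
The first inequality follows from $1-u=1-|z|^2+z(\bar z-w)$, and the second is symmetric to it. The third follows from \eqref{eq: phi} and $(1-|z|^2)(1-|w|^2)\leq(1-|u|)^2$. Thus $u(T)$ lies in
$$\Lambda=\{c\in\D : |1-c|\leq b(1-|c|)\}.$$
On $\Lambda$ we have $\cos\arg(1-c)\geq1/b$. We can therefore fix $p>1$ such that $\operatorname{Re}\,(1-c)^p$ is bounded below on $\Lambda$ by a positive multiple of $|1-c|^p$.

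The closure $\overline T$ of $T$ in $Q$ is the union of $T$ and the circle $\{(z,\bar z):|z|=1\}$, on which $u=1$. Gluing along $B\setminus T$ gives a noncompact almost complex manifold
$$X=M\cup(Q\setminus\overline T).$$
Blow up $X$ at $(\infty,0)$ and $(0,\infty)$, so that $u$ becomes a holomorphic map to $\CP^1$ outside $V$. Let $P$ be the open subset $V\cup\{|u|<1\}$ of the blow-up. It meets the two exceptional curves in disks $E_+$ and $E_-$, respectively. Near $E_+=\{z=\infty\}$ we have coordinates $(1/z,u)$, and near $E_-=\{w=\infty\}$ we have coordinates $(1/w,u)$.

The space $P\setminus(E_+\cup E_-)$ is obtained from $M$ by attaching the collars $\{1\leq|z|<\infty,\ |u|<1\}$ and $\{1\leq|w|<\infty,\ |u|<1\}$, so it is contractible. By the Thom isomorphism, a class in $H_2(P)$ is determined by its intersection numbers with $E_+$ and $E_-$.

A \emph{conic} is an embedded $J$-sphere $C\subset P$ with $C\cdot E_+=C\cdot E_-=1$. The curves $\{u=c\}$ with $c\in\D\setminus\Lambda$ are conics, which we call \emph{standard}. All conics are homologous, so they have square zero and distinct conics are disjoint. Their union $U$ is open, and it is a smooth sphere bundle over $U\cap E_+$. A nonstandard conic misses all the standard ones, and hence lies in $V\cup u^{-1}(\Lambda)$.

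A \emph{broken conic} is a union of two embedded $J$-spheres $C_+,C_-\subset P$ of square $-1$ with $C_+\cdot C_-=1$, $C_\pm\cdot E_\pm=1$ and $C_\pm\cdot E_\mp=0$.

\begin{proposition}\label{prop: conics}
Every point of $\overline U\setminus U$ lies on a broken conic, and $P$ contains at least one broken conic.
\end{proposition}

The proof rests on two lemmas, which keep conics from escaping to infinity. Since $B$ is contractible, there is a smooth equivariant map $f:M\to B$ which is the identity outside $V$. In case (b) we take $f=\operatorname{id}$. Extend $f$ by the identity to a map from $P$ to the blow-up of $Q$, and set
$$R=-\log|1-u\circ f|:P\to(-\log2,\infty).$$
By \eqref{eq: phi}, on $M$ we have $2R=(\beta(z)+\beta(w)-\phi_0)\circ f$. The function $\beta(z)=2\log\cosh(\frac12\operatorname{dist}(0,z))$ is proper, with bounded gradient and Hessian. Therefore, on any closed invariant subset of $M$ with compact quotient, $R$ is proper and has bounded first and second derivatives in an invariant metric. It follows from this and the definition of $\Lambda$ that $R$ is proper on $V\cup u^{-1}(\Lambda)$.

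Define closed subsets of $P\setminus V$ by
$$P_+=\{|1-u|\geq2a(1-|z|)\},\qquad P_-=\{|1-u|\geq2a(1-|w|)\}.$$
They contain $E_+$ and $E_-$, respectively, and they are closed in $P$ by \eqref{eq: tube}. Let $P_0=P\setminus(P_+\cup P_-)$. On $P_0\setminus V$ we have $|z|,|w|<1$ and $e^{\phi_0}<4a^2$. So $\overline{P_0}$ lies in a closed invariant subset of $M$ with compact quotient.

For a conic $C$, let $R_\pm$ be the value of $R$ at $C\cap E_\pm$. Below, $K$ denotes positive constants which do not depend on $C$.

\begin{lemma}\label{lem: harnack}
If $C$ is a nonstandard conic and $y\in C\cap P_\pm$, then
$$p\,|R(y)-R_\pm|\leq R(y)+K.$$
\end{lemma}

\begin{proof}
By symmetry we consider $P_+$, and we may assume that $y\notin E_+$. Let $\kappa\in\mathbb C$ with $|\kappa|=1/a$. For $1<|\zeta|\leq\infty$ consider, in the coordinates $(z,u)$, the holomorphic disk
$$D_\zeta=\{(\zeta-\kappa(1-u),\,u):u\in\D\},\qquad D_\infty=E_+.$$
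On $D_\zeta$ we have $|z|>1-|1-u|/a>0$, so $D_\zeta$ misses $T$ by \eqref{eq: tube}. It is properly embedded in $P$ and meets a standard conic once. Hence it meets $C$ exactly once, and transversely. The value of $u$ at the intersection point is thus a holomorphic function $g:\{1<|\zeta|\leq\infty\}\to\Lambda$, with $|1-g(\infty)|=e^{-R_+}$.

Write $y=(z,u)$ and $t=|1-u|=e^{-R(y)}<2$. Choose $\kappa$ so that $\kappa(1-u)$ is a positive multiple of $z$. Then $y\in D_\zeta$, where
$$|\zeta|=|z|+t/a\geq1+t/(2a).$$
Consequently $(|\zeta|+1)/(|\zeta|-1)\leq(4a+2)/t$. Harnack's inequality for the positive harmonic function $\operatorname{Re}\,(1-g)^p$, together with the choice of $p$, gives
$$t/K\leq(te^{R_+})^p\leq K/t.$$
Taking logarithms proves the lemma.
\end{proof}

\begin{lemma}\label{lem: depth}
If $C$ is a conic and $y\in C\cap P_0$, then there is a point $y'\in C\cap(P_+\cup P_-)$ with $|R(y')-R(y)|\leq K$.
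\end{lemma}

\begin{proof}
In case (a), the bounds on the derivatives of $R$ give a constant $K_1$, independent of $y$, such that
$$\psi=K_1\phi-\sqrt{1+(R-R(y))^2}$$
is $J$-convex on $P_0$. The maximum of $\psi$ on the compact set $C\cap\overline{P_0}$ is therefore attained at a point $y'\notin P_0$. Since $\phi$ is bounded on $\overline{P_0}$, the inequality $\psi(y')\geq\psi(y)$ bounds $|R(y')-R(y)|$.

In case (b), the spheres $\{z\}\times\CP^1$ and $\CP^1\times\{w\}$, for $z,w\in\D$, are $J$-holomorphic in $X$. The image of $C$ in $X$ meets each of them exactly once, transversely and positively. Let $\delta_0=\sup_{P_0}\delta$, and let $D\subset\D$ be the closed disk of radius $3\delta_0$ about $z_0=z(y)$. Over $D$ the conic is a graph $w=h(z)$.

Suppose that this graph lies in $P_0$. Then $\bar h:D\to\D$ is an orientation-reversing local diffeomorphism, so $\bar h(\partial D)$ has negative winding number about $\bar h(z_0)$. But $\bar h$ moves points by at most $\delta_0$, so this winding number is $+1$. Hence the graph contains a point $y'\in\partial P_0$. The distance from $y$ to $y'$ in $B$ is bounded, and so is $|R(y')-R(y)|$.
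\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: conics}]
We first show that the conics meeting a given compact subset of $P$ all lie in one compact subset. This is clear for standard conics. If $C$ is nonstandard, Lemma~\ref{lem: harnack} shows that the nonempty set $R(C\cap P_\pm)$ lies in the interval
$$I_\pm=\Big[\frac{pR_\pm-K}{p+1},\ \frac{pR_\pm+K}{p-1}\Big].$$
By Lemma~\ref{lem: depth}, $R(C)$ lies in the $K$-neighborhood of $I_+\cup I_-$. Since $C$ is connected, the distance between $I_+$ and $I_-$ is at most $2K$. An upper bound for $R$ at one point of $C$ therefore bounds one of $R_\pm$, then the other, and then $\max_CR$. The claim follows because $R$ is proper on $V\cup u^{-1}(\Lambda)$.

Next, for any compact subset of $P$ there is a closed $2$-form on $P$ which tames $J$ near that subset. Indeed, take a K\"ahler form $\Omega$ on the blow-up of $Q$ which equals $\omega_0$ on a sufficiently large compact subset of $B$. In case (b) we use $\Omega$. In case (a) we use $f^*\Omega+d(\lambda-f^*\lambda_0)$, where $\lambda=-d\phi\circ J$ and the second term is supported in $V$.

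Now let $C_\nu$ be conics through points converging to $y\in P$. They lie in a compact set and have equal areas. So a subsequence converges to a stable curve through $y$, in the class $[C]$ of the conics. Every nonconstant component has positive area, so it is nonzero in homology and meets $E_+\cup E_-$. Since $[C]\cdot E_\pm=1$, there are at most two such components, and they are simple. If there is only one, it is a conic by the adjunction formula.

Otherwise label them so that $C_\pm\cdot E_\pm=1$ and $C_\pm\cdot E_\mp=0$. They miss the standard conics with $c$ near $-1$, so $C_\pm\cdot[C]=0$. Hence $C_\pm^2=-n$, where $n=C_+\cdot C_-\geq1$. Adjunction gives
$$2=c_1([C])\leq(C_+^2+2)+(C_-^2+2)=4-2n,$$
with equality only if both spheres are embedded. So $C_+\cup C_-$ is a broken conic. This proves the first assertion.

If there were no broken conic, then $U$ would be open and closed, hence equal to $P$. Then $P\setminus(E_+\cup E_-)$ would be an annulus bundle over the disk $E_+$. This is impossible, because $P\setminus(E_+\cup E_-)$ is contractible.
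\end{proof}

\section{Symplectic type of the fillings}\label{sec: symp}

In this section we prove part (1) of Theorem~\ref{thm: main}. We first turn the broken conics into two rulings.

For an admissible pair $(M,J)$, consider the open subsets
$$X_1=M\cup(\D\times\{|w|\geq1\}),\qquad X_2=M\cup(\{|z|\geq1\}\times\D)$$
of $X$. The group $\Gamma^+$ acts on each with quotient a closed connected manifold, and the other elements of $\Gamma$ interchange them. They contain the $\Gamma^+$-invariant holomorphic disks $\Delta_1=\{(z,1/z):z\in\D\}$ and $\Delta_2=\{(1/w,w):w\in\D\}$, which we identify with $\D$.

A \emph{vertical sphere} is an embedded $J$-sphere in $X_1$ whose intersection number with $\D\times\{\infty\}$ is $1$. \emph{Horizontal spheres} in $X_2$ are defined symmetrically.

\begin{proposition}\label{prop: rulings}
The components $C_-$ and $C_+$ of a broken conic blow down to a vertical and a horizontal sphere, respectively. The vertical spheres are the fibers of a smooth bundle $\Pi_1:X_1\to\Delta_1$, and the horizontal spheres are the fibers of a smooth bundle $\Pi_2:X_2\to\Delta_2$. Moreover:
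\begin{enumerate}
\item the map $(\Pi_1,\Pi_2):M\to B$ is $\Gamma$-equivariant, and $\Pi_1^*\sigma+\Pi_2^*\sigma$ tames $J$;
\item for $|w|=1$, the map $\Pi_1(\cdot,w)$ is an orientation-preserving diffeomorphism of $\D$, and likewise for $\Pi_2(z,\cdot)$ with $|z|=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The image $A_-$ of $C_-$ in $X$ is an embedded sphere of square zero. It meets $\{w=\infty\}$ once transversely, at $(0,\infty)$, and it misses $\{z=\infty\}$. The maximum principle for $z$ on $A_-\setminus V$ shows that $A_-$ has no point with $|z|\geq1$. So $A_-$ is vertical. Similarly, the image $A_+$ of $C_+$ is horizontal, and $A_+\cdot A_-=1$.

The complement of $\D\times\{\infty\}$ in $X_1$ is contractible. Hence all vertical spheres are homologous to $A_-$. They have square zero and are pairwise disjoint, and their union is open. The disks $\Delta_1$ and $\D\times\{w\}$, for $|w|\geq1$, are properly homotopic to $\D\times\{\infty\}$ in $X_1$. So every vertical sphere meets each of these disks exactly once, transversely and positively.

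By Proposition~\ref{prop: conics}, some vertical sphere passes through $(0,\infty)\in\Delta_1$. We may compose the identification in Definition~\ref{def: adm} with any orientation-preserving isometry of $\D$, at the cost of conjugating $\Gamma$. These isometries act transitively on $\Delta_1$, so a vertical sphere passes through every point of $\Delta_1$. The union of the vertical spheres is thus a $\Gamma^+$-equivariant sphere bundle over $\Delta_1$. Its image in $X_1/\Gamma^+$ is open and compact, so the union is all of $X_1$. This gives $\Pi_1$, and $\Pi_2$ is obtained in the same way.

Equivariance and (2) follow from the construction. Every vertical sphere has intersection number $1$ with every horizontal sphere. So $\ker d\Pi_1$ and $\ker d\Pi_2$ are transverse complex lines at each point of $M$. Since $\Pi_i^*\sigma(v,Jv)\geq0$, with equality only for $v\in\ker d\Pi_i$, we get (1).
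\end{proof}

The map $(\Pi_1,\Pi_2)$ need not be the identity near infinity. We correct this with an isotopy due to Earle and McMullen \cite{em}. Let $O=\{(z,w)\in\D\times\overline\D:\varrho\geq r\}\subset X_1$, and note that $O/\Gamma^+$ is compact.

\begin{lemma}\label{lem: isotopy}
There is a smooth $\Gamma^+$-equivariant homotopy $F_s:O\to\D$, $s\in[0,1]$, with $F_0=\Pi_1$ and $F_1=z$, such that $F_s(\cdot,w)$ has positive Jacobian whenever $|w|=1$.
\end{lemma}

\begin{proof}
For $|w|=1$ let $h_w=\Pi_1(\cdot,w)$. By cocompactness, these diffeomorphisms are uniformly quasiconformal and move points a bounded distance. In particular they extend by the identity to $\partial\D$. Let $\mu_w$ be the Beltrami coefficient of $h_w$. Let $h_{w,s}$ be the quasiconformal self-map of the disk which has coefficient $(1-s)\mu_w$ and fixes $1,i,-1$. It is a diffeomorphism of $\D$. It depends continuously on $(w,s)$, both uniformly on $\overline\D$ and in $C^\infty_{loc}(\D)$ \cite{ab,es}.

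The Douady--Earle extension \cite{de} assigns to an orientation-preserving homeomorphism $h$ of $\partial\D$ an orientation-preserving diffeomorphism $\ex(h)$ of $\D$. It is continuous from the uniform topology to $C^\infty_{loc}$. It satisfies $\ex(\operatorname{id})=\operatorname{id}$, and $\ex(\gamma h\gamma')=\gamma\ex(h)\gamma'$ for M\"obius automorphisms $\gamma,\gamma'$ of $\D$. Set
$$F_s(\cdot,w)=\ex(h_{w,s}|_{\partial\D})^{-1}\circ h_{w,s}.$$
This is a path of diffeomorphisms from $h_w$ to the identity, continuous in $(s,z,w)$ together with its $z$-derivatives. Conjugating $h_w$ by $\gamma\in\Gamma^+$ replaces $h_{w,s}$ by $\gamma'h_{w,s}\gamma^{-1}$ for some M\"obius map $\gamma'$, and so conjugates $F_s(\cdot,w)$ by $\gamma$. Thus $F_s$ is equivariant.

The exponential map at $z$ identifies equivariant maps to $\D$ with sections of a vector bundle over the compact quotient. Make the homotopy stationary near $s=0,1$, and smooth it by convolution in the charts $(s,z,w)$, keeping the ends fixed. A close enough approximation still has positive Jacobian in $z$. Finally, extend this section from $|w|=1$ to $O$, with the prescribed values at $s=0,1$.
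\end{proof}

Now let $(M,J)$ come from a Stein filling $W$ as in Lemma~\ref{lem: adm}. Fix a smooth function $\chi:\mathbb R\to[0,1]$ which is $0$ near $(-\infty,1]$ and $1$ near $[2,\infty)$. For large $\ell$, define $\Psi_1:M\to\D$ by
$$\Psi_1=F_{\chi(\delta/\ell)}\ \text{ on }\{\delta\geq\ell\},\qquad \Psi_1=\Pi_1\ \text{ elsewhere}.$$
If $S$ is orientable, construct $\Psi_2$ from $\Pi_2$ in the same way. Otherwise define $\Psi_2$ by $\Psi_2(\gamma y)=\overline{\gamma\Psi_1(y)}$, where $\gamma$ is any element of $\Gamma\setminus\Gamma^+$. Then $\Psi=(\Psi_1,\Psi_2):M\to B$ is $\Gamma$-equivariant, and it is the identity on $\{\delta\geq2\ell\}$.

\begin{lemma}\label{lem: psi}
On $\{\ell\leq\delta\leq2\ell\}$, write $d\Psi$ in block form with respect to the factors of $B$, and use the product hyperbolic metric. As $\ell\to\infty$, the diagonal blocks are $C^1$-bounded, their determinants are bounded below by a positive constant, and the off-diagonal blocks are $O(1/\ell)$ in $C^1$. For large $\ell$, the form $\Psi^*\omega_0$ tames $J$, and $\Psi$ descends to a diffeomorphism $\widehat W\to T^*S$.
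\end{lemma}

\begin{proof}
It suffices to estimate $\Psi_1$. By equivariance we may keep $z$ in a compact subset of $\D$, and then $1-|w|=O(e^{-\delta})$. The map $F$ is smooth up to $|w|=1$. So its derivatives of order at most two are bounded in the hyperbolic metric, and those involving $w$ are $O(e^{-\ell})$. For $|w|$ near $1$, its Jacobian in $z$ is bounded below by Lemma~\ref{lem: isotopy}. The gradient and Hessian of $\delta$ are bounded on $\{\delta\geq1\}$, so those of $\chi(\delta/\ell)$ are $O(1/\ell)$. The chain rule gives the estimates.

In this region, $\Psi^*\omega_0=a_1\,z^*\sigma+a_2\,w^*\sigma+O(1/\ell)$, where $a_1$ and $a_2$ are bounded below by a positive constant. So $\Psi^*\omega_0$ tames $J=J_0$ there. It equals $\omega_0$ on $\{\delta\geq2\ell\}$, and it tames $J$ on the rest of $M$ by Proposition~\ref{prop: rulings}. The induced map $\widehat W\to T^*S$ is therefore a local diffeomorphism. It is the identity outside a compact set, so it is a covering of degree one.
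\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main} (1)]
The forms $d\lambda+t\,d(\Psi^*\lambda_0-\lambda)$, for $t\in[0,1]$, all tame $J$, and $\Psi^*\lambda_0-\lambda$ has compact support in $\widehat W$. Moser's argument turns $\Psi$ into a symplectomorphism $\Theta:\widehat W\to T^*S$ which is the identity outside a compact set. Let $\varphi^t$ and $\varphi_0^t$ be the Liouville flows of $\widehat W$ and $T^*S$. For large $t$, the symplectomorphism $\varphi_0^{-t}\circ\Theta\circ\varphi^t$ is the identity on $\widehat W\setminus\Int W=T^*S\setminus\Int D_\alpha$. Its restriction to $W$ is the required map.
\end{proof}

\section{Deformation type of the fillings}\label{sec: stein}

It remains to prove part (2) of Theorem~\ref{thm: main} and Corollary~\ref{cor: nonor}. We will join $J$ to $J_0$ through split structures, and the following proposition supplies convex functions along the way. Its proof adapts an argument of Sibony \cite{si} and Shcherbina \cite{sh} for complex manifolds, which combines the Hahn--Banach theorem with a local maximum principle.

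\begin{proposition}\label{prop: convex}
Let $J$ be a $\Gamma$-invariant split structure on $B$ which equals $J_0$ for large $\delta$. Then there is an invariant $J$-convex function on $B$ which equals $\phi_0$ for large $\delta$.
\end{proposition}

\begin{proof}
Choose $c_0>0$ such that $J=J_0$ on $\{\phi_0\geq c_0\}$, and take $T=\{\phi_0\leq c_0+2\}$. Then $(B,J)$ is admissible of type (b).

It suffices to find an invariant function $\psi$ which is $J$-convex on $T$. Indeed, let $\vartheta$ be a smooth convex function which is constant on $(-\infty,c_0]$ and is the identity on $[c_0+1,\infty)$. Let $\eta$ be an invariant cutoff function supported in $T$ and equal to $1$ on $\{\phi_0\leq c_0+1\}$. Then $\vartheta(\phi_0)+\varepsilon\eta\psi$ has the required properties for small $\varepsilon>0$.

Suppose that there is no such $\psi$. The Levi forms of smooth functions on $B/\Gamma$ form a linear space of continuous functions on the unit tangent bundle over $T/\Gamma$, and this space contains no positive function. By the Hahn--Banach theorem, some probability measure $\mu$ annihilates all Levi forms. Project the support of $\mu$ to $T/\Gamma$, and let $Y\subset T$ be the preimage. It is closed, invariant and nonempty.

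We claim that \emph{if $\psi$ is $J$-convex near $y\in Y$, then $\psi|_Y$ has no local maximum at $y$}. Otherwise, make the maximum strict by subtracting a small multiple of the squared distance to $y$. Compose $\psi$ with a convex nondecreasing function which vanishes below $\psi(y)-\varepsilon$ and has positive derivative at $\psi(y)$. Then multiply by a cutoff function supported in a small ball and equal to $1$ near $y$. For small $\varepsilon$, the Levi form of the result is nonnegative at all points of $Y$ and positive at $y$. Its integral against $\mu$ is positive, a contradiction.

We now use the conics to construct a function which violates the claim. By Proposition~\ref{prop: rulings}, the only vertical sphere through $(0,\infty)$ is $\{z=0\}$, and the only horizontal sphere through $(\infty,0)$ is $\{w=0\}$. So the only broken conic is $\{u=0\}$. It is disjoint from all conics and its complement is connected. Proposition~\ref{prop: conics} gives $U=P\setminus\{u=0\}$. The conics are therefore the fibers of a sphere bundle $\Pi:U\to\D\setminus\{0\}$.

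The set $Y'=\Pi(Y\cap U)$ is closed in $\D\setminus\{0\}$. It is nonempty because $Y$ is noncompact and $T\cap\{u=0\}$ is compact. It is a proper subset because the standard conics miss $T$. Hence some closed round disk in $\D\setminus\{0\}$ meets $Y'$ in a single point $c$ of its boundary. This gives a smooth function $\rho$ with $\rho(c)=0$, $d\rho(c)\neq0$, and $\rho<0$ on $Y'\setminus\{c\}$. Let $D\subset\D\setminus\{0\}$ be a small closed disk about $c$ on which $d\rho\neq0$. Near the compact set $Y_D=Y\cap\Pi^{-1}(D)$, consider
$$\psi=\rho\circ\Pi+\varepsilon|z|^n.$$

At a point of $Y_D$, let $v$ be a unit vector tangent to the conic. Then $\Lv(\rho\circ\Pi)(v)=0$, because $\rho\circ\Pi$ is constant on the conic. The function $\log|z|$ has no critical point along the conic there, because conics are transverse to the vertical spheres. In the following estimates $K$ is independent of $n$, and $\varepsilon$ is small in terms of $n$. The complex tangent line to the level set of $\psi$ is spanned by a vector $v'$ with $|v'-v|\leq K\varepsilon n|z|^n$. We obtain
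$$\Lv(\rho\circ\Pi)(v')\geq-K\varepsilon n|z|^n,\qquad \Lv(|z|^n)(v')\geq(n^2/K-Kn)|z|^n.$$
Fix $n$ large and then $\varepsilon$ small. Then $\Lv\psi(v')>0$ on $Y_D$, so $e^{q\psi}$ is $J$-convex near $Y_D$ for large $q$.

For small $\varepsilon$, the maximum of $\psi$ on $Y_D$ is attained over the interior of $D$. It is thus a local maximum of $e^{q\psi}|_Y$. This contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main} (2)]
Let $(J,\phi)$ and $\Psi$ be as in Lemmas~\ref{lem: adm} and~\ref{lem: psi}. On $\{\ell\leq\delta\leq2\ell\}$, the plane $\ker d\Psi_1$ is the graph of a linear map $H_1$ from the $w$-direction to the $z$-direction. Similarly $\ker d\Psi_2$ is the graph of a map $H_2$ in the opposite direction. Both maps are $O(1/\ell)$ in $C^1$. For $t\in[0,1]$ put
$$J^t=G_tJ_0G_t^{-1},\qquad G_t=\begin{pmatrix}1&tH_1\\ tH_2&1\end{pmatrix}.$$
The $H_i$ are complex linear near $\delta=\ell$ and vanish near $\delta=2\ell$. So $J^t$ extends by $J$ to an invariant structure on $M$, with $J^0=J$. The function $\phi_0$ has bounded first and second derivatives, and its Levi form for $J_0$ is the product metric. Hence, for large $\ell$, the function $\phi$ is $J^t$-convex for all $t$.

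By construction, $\Psi_*J^1$ is split and equals $J_0$ for large $\delta$. Complex structures on an oriented plane form a contractible space. So $\Psi_*J^1$ can be joined to $J_0$ through invariant split structures which equal $J_0$ outside a fixed tube. Each of them has a convex function as in Proposition~\ref{prop: convex}. Convexity is an open condition on the structure and is preserved by convex combinations of functions. A partition of unity in the parameter therefore gives a smooth family of convex functions from $\phi\circ\Psi^{-1}$ to $\phi_0$, all equal to $\phi_0$ outside a fixed tube.

Identifying $\widehat W$ with $T^*S$ by $\Psi$, we have joined $(J,\phi)$ to $(J_0,\phi_0)$ by a path of pairs $(J',\phi')$ which is constant outside a compact set and in which $\phi'$ is $J'$-convex. For each pair, $\lambda'=-d\phi'\circ J'$ is a Liouville form. Its Liouville field $Z'$ is gradient-like for $\phi'$, since $d\phi'(Z')=d\lambda'(Z',J'Z')$. After a generic perturbation of the functions, this is a Weinstein homotopy on a large sublevel set. At its two ends we have $W$ and $DT^*S$, with trivial collars attached. By Cieliebak and Eliashberg \cite[Theorem 1.1 and Chapter 15]{ce}, Stein domains whose Weinstein structures are deformation equivalent are Stein deformation equivalent.
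\end{proof}

For the corollary we rely on the following results.

\begin{theorem}[Wendl \cite{we}, Niederkr\"uger and Wendl \cite{nw}]\label{thm: nw}
Every strong (respectively weak) filling of a planar contact $3$-manifold can be deformed through strong (respectively weak) fillings to a Stein filling or a blow-up of one.
\end{theorem}

\begin{theorem}[{Lisi, Van Horn-Morris and Wendl \cite[Theorem 1.5]{lvw}}]\label{thm: lvw}
Suppose that a strongly fillable contact $3$-manifold is supported by a Lefschetz-amenable spinal open book with planar pages. Then the Stein deformation classes of its Stein fillings are in bijection with the isomorphism classes of allowable bordered Lefschetz fibrations which induce this spinal open book.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor: nonor}]
The contact manifold $(ST^*N_k,\xi_{can})$ is planar \cite{oo}. By Theorem~\ref{thm: nw}, the statement about weak fillings follows from the one about Stein fillings. For $k\geq3$ the latter is Theorem~\ref{thm: main} (2).

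For $k=2$, let $A=DT^*S^1$. With its corners rounded, $DT^*N_2$ is the quotient of $A\times A$ by
$$(x,p_x,y,p_y)\mapsto(x+\pi,p_x,-y,-p_y).$$
The first projection makes this quotient an annulus bundle over an annulus. The induced spinal open book supports $\xi_{can}$. It has annular pages, two paper components, and one vertebra, an annulus which doubly covers the base. By the Riemann--Hurwitz formula, if an annulus is a branched double cover of a surface with two boundary components, then the cover is unbranched and the surface is an annulus. So the spinal open book is Lefschetz-amenable, and every Lefschetz fibration inducing it has annular base and fiber.

The number of critical points of such a fibration is the Euler characteristic of its total space. For a Stein filling this is zero, since $b_1=1$ and $b_2=0$ by \cite[Proposition 2.1]{lo}. The fibration is thus the unique oriented annulus bundle over an annulus whose monodromy interchanges the boundary circles of the fiber. Theorem~\ref{thm: lvw} finishes this case.

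Finally, let $W$ be a minimal strong filling, with $k\geq3$. Deform it through strong fillings to a Stein filling. By Gray's theorem we may keep the contact structure on the boundary fixed, and we denote the contact forms by $\alpha_t$. By \cite[Proposition 2.1]{lo}, we have $H^2(W,\partial W;\mathbb R)\cong H_2(W;\mathbb R)=0$. So the Liouville forms near the boundary extend to a smooth family of global primitives. The completions $W\cup(T^*N_k\setminus D_{\alpha_t})$ then form a family of Liouville manifolds which is constant outside a compact set. Moser's argument and Theorem~\ref{thm: main} (1) give a symplectomorphism $\widehat W\to T^*N_k$ which is the identity outside a compact set. Conjugating it by the Liouville flows, as in Section~\ref{sec: symp}, completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960).

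\bibitem{ce} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem{do} K. Diederich and T. Ohsawa, \emph{Harmonic mappings and disc bundles over compact K\"ahler manifolds}, Publ. Res. Inst. Math. Sci. 21 (1985).

\bibitem{de} A. Douady and C. J. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).

\bibitem{em} C. J. Earle and C. McMullen, \emph{Quasiconformal isotopies}, in: Holomorphic functions and moduli I, Math. Sci. Res. Inst. Publ. 10, Springer, 1988.

\bibitem{es} C. J. Earle and A. Schatz, \emph{Teichm\"uller theory for surfaces with boundary}, J. Differential Geom. 4 (1970).

\bibitem{gwy} Y. Gao, W. Wu and T. Yuan, \emph{Nearby Lagrangians in the cotangent bundle of the Klein bottle}, arXiv:2611.01506.

\bibitem{gz} H. Geiges and K. Zehmisch, \emph{Symplectic fillings of unit cotangent bundles of hyperbolic surfaces}, arXiv:2401.07687.

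\bibitem{gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{hi} R. Hind, \emph{Holomorphic filling of $\mathbb{RP}^3$}, Commun. Contemp. Math. 2 (2000).

\bibitem{hls} H. Hofer, V. Lizan and J.-C. Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. 7 (1997).

\bibitem{lmy} T.-J. Li, C. Y. Mak and K. Yasui, \emph{Calabi--Yau caps, uniruled caps and symplectic fillings}, Proc. Lond. Math. Soc. 114 (2017).

\bibitem{lo} Y. Li and B. Ozbagci, \emph{Fillings of unit cotangent bundles of nonorientable surfaces}, Bull. Lond. Math. Soc. 50 (2018); arXiv:1609.01891.

\bibitem{lvw} S. Lisi, J. Van Horn-Morris and C. Wendl, \emph{On symplectic fillings of spinal open book decompositions II: Holomorphic curves and classification}, arXiv:2010.16330.

\bibitem{mc} D. McDuff, \emph{The structure of rational and ruled symplectic $4$-manifolds}, J. Amer. Math. Soc. 3 (1990).

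\bibitem{nw} K. Niederkr\"uger and C. Wendl, \emph{Weak symplectic fillings and holomorphic curves}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem{oo} T. Oba and B. Ozbagci, \emph{Canonical contact unit cotangent bundle}, arXiv:1601.05574.

\bibitem{oz} B. Ozbagci, \emph{Legendrian surgery on the unit cotangent bundle of the Klein bottle and infinitely many Stein fillings}, arXiv:2611.19217.

\bibitem{sh} N. Shcherbina, \emph{On compacts possessing strictly plurisubharmonic functions}, arXiv:2004.14469.

\bibitem{si} N. Sibony, \emph{Levi problem in complex manifolds}, arXiv:1610.07768.

\bibitem{sm} S. Sivek and J. Van Horn-Morris, \emph{Fillings of unit cotangent bundles}, Math. Ann. 368 (2017); arXiv:1510.06736.

\bibitem{we} C. Wendl, \emph{Strongly fillable contact manifolds and $J$-holomorphic foliations}, Duke Math. J. 151 (2010).

\bibitem{web} C. Wendl, \emph{Holomorphic curves in low dimensions}, Lecture Notes in Math. 2216, Springer, 2018.

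\end{thebibliography}

\end{document}
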